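# Instantons of every rank from a self-dual harmonic 2-form without zeros, and flat bundles on 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** A self-dual harmonic 2-form without zeros is symplectic, and Taubes' theorems then tie the Seiberg–Witten equations to pseudo-holomorphic subvarieties. This article uses those subvarieties to produce anti-self-dual connections of every rank. When $b^+>1$, each rank and first Chern class has an energy bound below which every Riemannian metric admits a projectively anti-self-dual connection. As a consequence, if $G$ is any compact, connected, semisimple Lie group, a principal $G$-bundle over a compact orientable 3-manifold has a flat connection if and only if its pull-back by every map from the 2-sphere is trivial.

## 1 Introduction

Let $X$ be a closed, connected, oriented 4-manifold and let $\omega$ be a self-dual harmonic 2-form. In [T1], Taubes studies the pseudo-holomorphic subvarieties that $\omega$ defines off its zero set $Z$. That work belongs to a program for drawing gauge-theoretic and topological conclusions from such subvarieties. The present article shows that when $Z$ is empty, the subvarieties force the existence of Yang–Mills instantons in every rank. This settles the existence problem for flat connections on orientable 3-manifolds with compact, connected, semisimple structure group.

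**Definition 1.1** The *discriminant* of a complex vector bundle, or K-theory class, $V$ of rank $n$ is
$$\Delta(V)=c_1^2-2n\,\mathrm{ch}_2=2n\,c_2-(n-1)c_1^2 .$$
An *instanton* on $V$ is a unitary connection $A$ with $(F_A^+)_0=0$. The subscript denotes the trace-free part.

By Chern–Weil theory, the energy $\|(F_A)_0\|_{L^2}^2$ of an instanton is a fixed positive multiple of $\Delta(V)$. In particular, an instanton exists only if $\Delta(V)\ge0$. This is the Bogomolov inequality.

**Definition 1.2** A principal bundle over a manifold $Y$ is *spherically trivial* if its pull-back by every map $S^2\to Y$ is trivial.

A flat bundle is spherically trivial. The simplest form of the result is the converse:

*In dimension three, 2-spheres give the only obstruction to a flat connection.*

### 1.a Examples

**Example 1.3** Let $f$ be an orientation preserving diffeomorphism of a closed oriented surface $F$ of positive genus. Its mapping torus is aspherical, and every $G$-bundle on $F$ extends over it. By Theorem 1.7, $f$ has a fixed point in every component of $\mathrm{Hom}(\pi_1F,G)/G$.

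**Example 1.4** Zero surgery on a non-trivial knot in $S^3$ is irreducible [Ga]. By Theorem 1.7, for every $N\ge2$ the knot group has a representation in $SU(N)$ that sends the longitude to the scalar $e^{2\pi i/N}$. It is irreducible, because the longitude has determinant one on each invariant subspace.

**Example 1.5** Suppose that $X$ contains an embedded sphere of square zero on which a class $w$ is non-zero modulo $N$. Stretch the metric along the boundary $S^1\times S^2$ of a tubular neighborhood. The energy of rank $N$ instantons with $c_1=w$ must then tend to infinity. Thus Theorem 1.6 fails for $S^2\times S^2$, where $b^+=1$. It also fails for connected sums with $S^2\times S^2$, so the hypothesis that $Z$ is empty cannot simply be dropped.

### 1.b The main theorems

**Theorem 1.6** *Let $X$ be a closed, connected symplectic 4-manifold with $b^+>1$. Fix $N\ge2$ and $w\in H^2(X;\mathbb Z)$. There is a constant $\Delta_0$ such that every Riemannian metric on $X$ admits an instanton on some bundle $V$ of rank $N$ with $c_1(V)=w$ and $\Delta(V)\le\Delta_0$.*

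**Theorem 1.7** *Let $Y$ be a compact orientable 3-manifold, with or without boundary. Let $G$ be a compact, connected, semisimple Lie group. A principal $G$-bundle over $Y$ has a flat connection if and only if it is spherically trivial.*

The proof counts instantons of rank $k+1$ that carry $k$ twisted harmonic spinors. A cobordism identifies this count, modulo two, with the count in rank $k$. The sections are as follows.

- Section 2, *Subvarieties and line bundles*: the input from symplectic geometry.
- Section 3, *Limits*: the equations and their compactness.
- Section 4, *The endomorphisms $P$ and $\Phi$*: a device for detecting parallel lines.
- Section 5, *Perturbations*: transversality compatible with bubbling.
- Section 6, *Raising the rank*: the cobordism.
- Section 7, *Instantons and flat connections*: the proofs of the two theorems.

Three conventions are used. The letter $\zeta$ denotes a positive constant that can change from line to line. Line bundles are identified with their first Chern classes and written additively. A *lattice class* is an element of $H^2(X;\mathbb Z)$ modulo torsion.

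### 1.c A comment about earlier work

Theorem 1.7 is due to Kronheimer and Mrowka [KM2] for $SO(3)$, and to Daemi, Iida and Scaduto [DIS] for $PU(3)$. Those proofs use the instanton Floer homology of $S^1\times F$ in ranks two and three. No Floer theory is used here. The passage from four dimensions to three follows [KM1].

The use of non-abelian monopoles as a cobordism between instantons and Seiberg–Witten solutions is due to Pidstrigach and Tyurin [PT] and to Okonek and Teleman [OT]. Feehan and Leness [FL] carried it out in rank two when the Seiberg–Witten solutions occur without bubbles. Zentner [Z1] proposed the higher rank version, and Mochizuki [Mo] uses an induction on the rank for algebraic surfaces. The removal of unwanted reducible solutions by a trace argument adapts an idea from [Z2].

The new ingredients are the non-local terms of Sections 4–6 and the choice of line bundles in Section 2. Together they eliminate all bubbling, so no gluing theorem is needed.

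Two things are not proved. The article does not treat forms with $Z\neq\emptyset$, for which see [T4] and [Ge]. It also does not compute Kronheimer's polynomial invariants [Kr].

## 2 Subvarieties and line bundles

Fix $N$ and $w$, and put $M=N-1$. Blow up $X$ at $8M+2$ points, with exceptional classes $e_j$. Until subsection 7.b, $X$ denotes the blow-up. Perturb its symplectic form $\omega$ so that $[\omega]\cdot a\ne0$ for every non-zero rational class $a$. Let $K$ be the canonical class.

Choose a generic compatible almost complex structure $J$, and let $g_0$ be the associated metric. Each $e_j$ is then represented by an embedded pseudo-holomorphic sphere, and each irreducible subvariety $C$ of geometric genus $g$ has $K\cdot C\le g-1$; see [MS]. The adjunction inequality $C^2+K\cdot C\ge2g-2$ now gives
$$C^2\ge K\cdot C,\qquad\text{and}\qquad C^2\ge0\ \text{ unless }\ C^2=K\cdot C=-1. \tag{2.1}$$

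Call a lattice class *effective* if it is a sum, possibly empty, of classes of irreducible subvarieties. Let $\mathcal B$ be the set of non-zero lattice classes $E$ such that $E$ and $K-E$ are both effective. The subvarieties involved have area at most $K\cdot[\omega]$, so $\mathcal B$ is finite.

**Lemma 2.1** *There is an integral class $H$, divisible by $N$ and orthogonal to all $e_j$, with $H^2>0$ and the following property. Each $E\in\mathcal B$ satisfies $E\cdot H\ge0$ and $E\cdot e_j\le0$ for all $j$, and at least one of these inequalities is strict.*

**Proof of Lemma 2.1** Add subvarieties representing $E$ and $K-E$ to get one representing $K$. Since $K\cdot e_j<0$, the sphere $e_j$ is a component, say of multiplicity $b$. Suppose that another component $C$, of multiplicity $a$, has $C\cdot e_j=q\ge1$.

If $C^2\ge0$, then $K\cdot C\ge aC^2+bq>C^2$, contrary to (2.1). Otherwise,
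$$-2=K\cdot C+K\cdot e_j\ge(q-1)(a+b)\ge0,$$
which is absurd. Thus $E$ is a sum of spheres $e_j$ and of subvarieties disjoint from all of these spheres.

Take a rational class represented by a form that tames $J$, and project it orthogonally to the $e_j$. The result has positive square and is positive on subvarieties disjoint from the $e_j$. A suitable multiple serves as $H$. ∎

Let $S^\pm$ be the spinor bundles of the canonical spin$^c$ structure. Write $\chi(V)$ for the complex index of the Dirac operator on $S^+\otimes V$. For a line bundle $x$,
$$\chi(x)=\chi_h+\tfrac12(x^2-K\cdot x),\qquad \chi_h=\tfrac12(1-b_1+b^+).$$

Use Clifford multiplication to identify imaginary self-dual forms with trace-free Hermitian endomorphisms of $S^+$. The Weitzenböck formula then reads $D_A^*D_A=\nabla_A^*\nabla_A+F_A^+$, up to a bounded term that does not depend on $A$. For $\phi\in S^+\otimes V$, put
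$$\sigma(\phi)=\mathrm{tr}_{S^+}(\phi\phi^*),\qquad \mu(\phi)=\phi\phi^*-\tfrac12\,1\otimes\sigma(\phi).$$
Below, $\mathrm{tr}$ and the subscript $0$ refer to the factor $V$. Norms of endomorphisms are Hilbert–Schmidt norms.

The Seiberg–Witten equations on a line bundle $E$, with perturbation $\nu$, are
$$D_B\psi=0,\qquad F_B^+=\mu(\psi)+\nu. \tag{2.2}$$
Taubes' perturbations $\nu_r$ differ from a fixed form by a multiple $r$ of $\omega$. Two of his theorems are needed.

- For large $r$, (2.2) has exactly one solution on the trivial bundle, up to gauge. It is non-degenerate and has $\psi\ne0$ [T2].
- If a non-trivial bundle $E$ has solutions for an unbounded set of $r$, then $E$ is Poincaré dual to a non-empty pseudo-holomorphic subvariety with positive multiplicities [T3].

Let $\langle\!\langle\cdot\rangle\!\rangle$ denote projection to the self-dual harmonic forms. For a line bundle $a$, put $a^+=\langle\!\langle F^+\rangle\!\rangle$, using any connection on $a$. Extend this linearly to rational classes. By the choice of $\omega$, the map $a\mapsto a^+$ is injective. Let $\mathcal W$ be its image and put
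$$\mathcal W^*=\{a+\tau b:\ a,b\in\mathcal W,\ \tau\in\mathbb R\}.$$
This is a countable union of lines. It has empty interior because $b^+>1$.

**Proposition 2.2** *Each lattice class $E$ has a perturbation $\nu_E$ with $\langle\!\langle\nu_E\rangle\!\rangle\notin\mathcal W^*$ and the following properties.*

- *If $E\notin\mathcal B\cup\{0\}$, then (2.2) has no solution on any line bundle with lattice class $E$.*
- *If $E=0$, then the line bundles with this lattice class carry exactly one solution $(B_0,\psi_0)$ in all. It lives on the trivial bundle, is non-degenerate, and has $\psi_0\ne0$.*

**Proof of Proposition 2.2** If $E$ is zero or is not effective, use $\nu_r$ with $r$ large. If $K-E$ is not effective, do the same for $K-E$ and apply charge conjugation. By compactness, the stated properties survive small changes of the perturbation. Such a change moves its harmonic part off $\mathcal W^*$. ∎

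**Proposition 2.3** *There are line bundles $x_1,\dots,x_M$ such that the bundles $V_k=\underline{\mathbb C}\oplus x_1\oplus\dots\oplus x_k$ have these properties for $1\le k\le M$:*

1. $\chi(x_k)=-1$.
2. $\chi(x_k-x_i)\le0$ *for* $1\le i<k$.
3. *The lattice class of $c_1(V_k)$ is primitive. Off the exceptional spheres, $c_1(V_k)\equiv w$ modulo $N$.*
4. *For each $E\in\mathcal B$, the K-theory class $[V_k]-[x_k+E]$ has negative discriminant.*

**Proof of Proposition 2.3** Let $I_k=\{8k-7,\dots,8k\}$ and put
$$n_k=-H+(H^2/8)^{1/2}\sum_{j\in I_k}e_j .$$
Then $n_k\cdot n_l=H^2>0$ for $k\ne l$. The $x_k$ are chosen in order, subject also to $n_l\cdot x_k>0$ for $l>k$. Take
$$x_k=-tH+z+\sum_j m_je_j ,$$
where $z=w$ if $k=1$ and $z=0$ otherwise.

First fix large integers $m_j$ for $j\notin I_k$. Arrange that $e_{8M+1}$ and $e_{8M+2}$ have consecutive coefficients in $c_1(V_k)$. This gives the third property.

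Put $T(m)=m(m-1)/2$. The first property asks that
$$\sum_{j\in I_k}T(m_j)=\chi(-tH+z)+1-\sum_{j\notin I_k}T(m_j).$$
The right side is $\tfrac12H^2t^2+O(t)$. For large $t$, write it as $8T(a)+u_1^2+\dots+u_4^2$ with $\sum u_i^2<8a$, using the four squares theorem. Since $T(a+u)+T(a-u)=2T(a)+u^2$, the eight numbers $a\pm u_i$ solve the equation.

With this choice, $x_k/t\to n_k$ as $t\to\infty$. Hence, for large $t$, one has $n_l\cdot x_k>0$ when $l>k$. Also, for $i<k$,
$$\chi(x_k-x_i)=\chi(x_k)+\chi(-x_i)-\chi_h-x_k\cdot x_i\le0 .$$

Finally, the discriminant in the fourth property is
$$\Delta(V_{k-1})-2c_1(V_{k-1})\cdot E+(k+1)E^2+2k\,x_k\cdot E .$$
Lemma 2.1 gives $x_k\cdot E\le z\cdot E-\min(t,\min_j m_j)$. As $\mathcal B$ is finite, the discriminant is negative when $t$ and all the $m_j$ are large. ∎

Choose connections $a_k$ on $x_k$, in order, so that:
$$\text{for } i<k,\text{ the Dirac operator on } S^+\otimes(x_k-x_i)\text{ defined by } a_k+B_0-a_i \text{ is injective.} \tag{2.3}$$
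A generic $a_k$ will do. By unique continuation, $(a,\phi)\mapsto D_a\phi$ is a submersion at its zeros with $\phi\neq0$. For generic $a$, the non-zero harmonic spinors thus form a manifold of dimension $2\chi(x_k-x_i)\le0$, so there are none.

Give $\det V_k$ the connection $\sum_{i\le k}(a_i+B_0)$.

## 3 Limits

Fix $p>4$. Let $V$ be a Hermitian bundle of rank $n\geq2$ with a fixed connection on its determinant. A *configuration* is a tuple $(A,\phi_1,\dots,\phi_k)$ of class $L^p_1$. Here $A$ is a unitary connection that induces the fixed one, and $\phi_i$ is a section of $S^+\otimes V\otimes x_i^{-1}$ with $L^2$ norm one.

The gauge group consists of the determinant one automorphisms of $V$, together with constant phase rotations of each $\phi_i$. It is taken modulo the copy of $\mathbb Z/n$ that acts trivially.

A *splitting* of a configuration is a parallel orthogonal decomposition $V=V'\oplus V''$, with both summands non-zero, such that each $\phi_i$ takes values in one summand. A configuration is *irreducible* if it has no splitting. Its stabilizer is then trivial.

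The equations to be studied have the form
$$(F_A^+-\mathfrak p)_0=0,\qquad D_A\phi_i=\mathfrak q_i\quad(1\le i\le k), \tag{3.1}$$
where $\varpi=(\mathfrak p,\mathfrak q_1,\dots,\mathfrak q_k)$ is a perturbation. Their index modulo gauge is
$$2\big(\chi_h-\chi(V^*\otimes V)\big)+2\sum_i\big(\chi(V\otimes x_i^{-1})-1\big).$$

Let $V[\ell]$ be the bundle with the same rank and determinant as $V$, and with $c_2$ smaller by $\ell$. On $V_k$, the index is $2(\chi_h-\chi(V_k)-k)=0$. It follows that
$$\text{the index on } V_k[\ell] \text{ is } -2(k+2)\ell. \tag{3.2}$$

**Lemma 3.1** *Suppose that $\|\phi\|_{L^2}=1$, that $|D_A\phi|\le\zeta$, and that $\langle F_A^+\phi,\phi\rangle\ge-\zeta|\phi|^2$. Then $\sup|\phi|$ and $\|\nabla_A\phi\|_{L^2}$ are bounded in terms of $\zeta$.*

**Proof of Lemma 3.1** Pair the Weitzenböck formula with $|\phi|^{2m}\phi$ and integrate by parts. After absorbing the cross terms, one finds
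$$\int|\phi|^{2m}\,\big|d|\phi|\big|^2\le\zeta\int|\phi|^{2m}(1+|\phi|^2),$$
with $\zeta$ independent of $m$. Moser iteration bounds $\sup|\phi|$. The same identity with $m=0$ bounds $\nabla_A\phi$ in $L^2$. ∎

**Definition 3.2** A sequence of configurations on $V$ *converges weakly* to a configuration on $V[\ell]$ if two conditions hold.

- The quantities $|F_A^+|$ and $|\phi_i|$ are uniformly bounded.
- Off a finite set $\Sigma$, there are determinant preserving bundle identifications under which the sequence converges weakly in $L^p_{1,\mathrm{loc}}$, and hence locally uniformly.

**Proposition 3.3** *A sequence with $|F_A^+|$ and $|D_A\phi_i|$ uniformly bounded has a weakly convergent subsequence, with $\ell\ge0$. If $\ell=0$, then $\Sigma$ can be taken to be empty.*

**Proof of Proposition 3.3** For the connections this is Uhlenbeck's compactness theorem, with removal of singularities for connections of finite energy; see [U1], [U2] and [DK, Section 4.4]. The bound on $F_A^+$ gives $L^p_1$ bounds in Coulomb gauge on balls of small energy. It also shows that concentrating energy is anti-self-dual, so each concentration point lowers $c_2$.

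By Lemma 3.1 and elliptic estimates, a subsequence of the spinors converges off $\Sigma$. The limits are bounded, lie in $L^2_1$, and have norm one. Elliptic regularity puts them in $L^p_1$ across $\Sigma$. ∎

Splittings pass to weak limits after taking a subsequence, because parallel projections do. The ranks and first Chern classes of the summands are eventually those of the limit.

Consider a rule that assigns to each configuration a section of a bundle built from $V$ and from fixed bundles. Call the rule *natural* if it has these properties:

- It commutes with bundle isomorphisms.
- It is smooth as a map into $L^p_1$.
- Along a weakly convergent sequence, its values are uniformly bounded and converge locally uniformly off $\Sigma$ to its value at the limit.

Natural terms have compact derivative as maps into $L^p$, so they do not affect the index. If $\varpi$ is natural, a weak limit of solutions of (3.1) is a solution. If also $\ell=0$, elliptic estimates give convergence in $L^p_1$ modulo gauge.

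Let $R=(1+\nabla_A^*\nabla_A)^{-1}$, on $V$ or on $\mathrm{End}\,V$. Let $R_0$ be the same operator on functions. Kato's inequality gives $|R\xi|\le R_0|\xi|$.

**Lemma 3.4** *If $\xi$ is natural, then so is $R\xi$.*

**Proof of Lemma 3.4** Only the last property needs comment. Along a weakly convergent sequence, $R\xi$ is bounded in $L^\infty$, in $L^2_1$, and in $L^p_{2,\mathrm{loc}}$ off $\Sigma$. Any limit solves the limiting equation off $\Sigma$. It does so on all of $X$, since finite sets have zero capacity. That equation has only one solution. ∎

## 4 The endomorphisms $P$ and $\Phi$

Let $\phi$ be one of the spinors in a configuration. Define
$$\Theta=R\,\sigma(\phi),\qquad \theta=\mathrm{tr}\,\Theta=R_0|\phi|^2,\qquad P=\Theta/\theta,\qquad \varrho=\int_X(\theta-|\Theta|).$$
The kernel of $R_0$ is bounded below by a positive constant. Thus $\theta\ge\zeta^{-1}$, and $P$ and $\varrho$ are natural. When $\varrho>0$, also define
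$$\Phi=\frac{P(1-P)^2}{\mathrm{tr}\,\big(P(1-P)^2\big)} .$$
If $\phi$ takes values in a parallel subbundle, then $P$ and $\Phi$ are endomorphisms of that subbundle, extended by zero.

**Lemma 4.1** *The following are true.*

1. *$P\ge0$, $\mathrm{tr}\,P=1$, and $\int\langle P\phi,\phi\rangle\ge1/n$.*
2. *$\varrho\ge0$, with equality exactly when $\phi$ takes values in a parallel line subbundle. In that case $P$ is the projection to the line.*
3. *$\Phi$ is well defined when $\varrho>0$. If $\beta$ is a smooth function that vanishes near $0$, then $\beta(\varrho)\Phi$ is natural.*
4. *$\Phi\ge0$, $\mathrm{tr}\,\Phi=1$, and $1-\Phi\ge P/3n$.*
5. *At any point, $\mathrm{tr}(\Phi P)\to0$ as $P$ approaches a projection of rank one.*

**Proof of Lemma 4.1** The section $\Theta$ is the unique minimizer of $\int|\nabla_A\Theta|^2+|\Theta-\sigma|^2$. Pointwise projection to the cone of non-negative endomorphisms does not increase this functional. Hence $\Theta\ge0$, and so $n^{-1/2}\theta\le|\Theta|\le\theta$.

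Put $\hat\Theta=\Theta/|\Theta|$. A direct calculation gives
$$(1+d^*d)|\Theta|=\langle\hat\Theta,\sigma\rangle-|\Theta|\,|\nabla_A\hat\Theta|^2 . \tag{4.1}$$
Since $\int\theta=1$, integration gives $\int\langle\hat\Theta,\sigma\rangle\ge n^{-1/2}$. The first assertion follows.

Equation (4.1) also gives
$$(1+d^*d)(\theta-|\Theta|)=\big(|\phi|^2-\langle\hat\Theta,\sigma\rangle\big)+|\Theta|\,|\nabla_A\hat\Theta|^2 .$$
Both terms on the right are non-negative, and their sum has integral $\varrho$. If $\varrho=0$, then $\hat\Theta$ is a parallel projection of rank one whose image contains $\phi$. The converse is clear. This proves the second assertion.

The lower bound on the kernel of $R_0$ gives $\theta-|\Theta|\ge\zeta^{-1}\varrho$ everywhere. Thus $1-|P|\ge\zeta^{-1}\varrho/\theta$. This keeps the denominator of $\Phi$ away from zero and proves the third assertion.

Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $P$, and put $q_i=\lambda_i(1-\lambda_i)^2$. If $\lambda_i\ge\frac12$, then $\sum_{j\ne i}q_j\ge(1-\lambda_i)/4\ge q_i/4$. If $\lambda_i\le\frac12$, then some $j\ne i$ has $\lambda_j\ge1/2n$, and so $q_j\ge\lambda_i^2/2n\ge\lambda_iq_i/2n$. In both cases
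$$1-q_i\Big/\sum_jq_j\ \ge\ \lambda_i/3n .$$
This proves the fourth assertion. The fifth follows from $q_1\le(1-\lambda_1)^2$ and $\sum_{j>1}q_j\ge\lambda_1^2(1-\lambda_1)$. ∎

## 5 Perturbations

**Proposition 5.1** *There are separable Banach spaces $0=\mathcal P_0\subset\mathcal P_1\subset\dots\subset\mathcal P_M$ of natural, gauge equivariant perturbations, defined on all the bundles $V_j[\ell]$, with these properties.*

1. *An element $\varpi\in\mathcal P_k$ depends only on $A,\phi_1,\dots,\phi_k$. It has $\mathrm{tr}\,\mathfrak p=0$ and $\mathfrak q_i=0$ for $i>k$. Its values are bounded pointwise by $\|\varpi\|$.*
2. *Suppose that $\phi_1,\dots,\phi_k$ take values in a parallel subbundle $U$. Then $\varpi\in\mathcal P_k$ takes the value that it has on the induced configuration on $U$, extended by zero.*
3. *At an irreducible configuration with $k$ spinors, the values of the elements of $\mathcal P_k$ are dense in the $L^p$ target space of (3.1).*

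**Proof of Proposition 5.1** There are two steps.

**Step 1** A smooth section $u$ of $S^+\otimes x_i^{-1}$ contracts with $\phi_i$ to give a section $\phi_i(u)$ of $V$. A *word* is a complex linear combination of products of the following operators on $L^2(V)$:

- the operator $R$;
- multiplication by a smooth function;
- the operators $\xi\mapsto\langle\xi,\phi_i(u)\rangle_{L^2}\,\phi_i(u')$, for $i\le k$.

A *section of weight $i$* is one of the form $R^2W\phi_i(u)$, with $W$ a word. It is natural. It is also uniformly bounded over all configurations, since $R_0^2$ maps $L^2$ to $L^\infty$.

The basic perturbations are of two kinds. The first is $\mathfrak q_i=v\otimes\xi$, with $\xi$ of weight $i$ and $v$ a smooth section of $S^-\otimes x_i^{-1}$. The second is
$$\mathfrak p=\gamma\otimes\big(h-(\mathrm{tr}\,h)P_1\big),\qquad h=\xi\xi'^*+\xi'\xi^* .$$
Here $\gamma$ is a smooth imaginary self-dual form, $\xi$ and $\xi'$ have weight $1$, and $P_1$ is the endomorphism $P$ made from $\phi_1$.

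Take all the data from countable dense sets, and list the resulting perturbations as $\varpi_\alpha$. Choose a countable family of bounded open sets that covers the configuration spaces. Let $C_\alpha\ge1$ bound the supremum of $\varpi_\alpha$, and also its derivatives up to order $\alpha$ on the first $\alpha$ of these sets. Let $\mathcal P_k$ consist of the sums $\sum c_\alpha\varpi_\alpha$ that involve only the first $k$ spinors, with norm $\sum C_\alpha|c_\alpha|$. The first two properties hold by construction.

**Step 2** Fix an irreducible configuration and a section $\phi_i(u)\ne0$. Let $\Pi$ be the orthogonal projection to the closure of the set of all $W\phi_i(u)$. The words are closed under adjoints, so $\Pi$ commutes with all of them.

Since $\Pi$ commutes with functions, it is a measurable field of projections. Since it commutes with $R$, it preserves $L^2_2$ and commutes with $\nabla_A^*\nabla_A$. It then commutes with each commutator $[\nabla_A^*\nabla_A,f]$, and hence with covariant derivatives. Thus $\Pi$ is parallel.

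Finally, $\Pi$ commutes with the rank one operators. So each $\phi_j$ takes values in the image or in the kernel of $\Pi$. Irreducibility now forces $\Pi=1$.

The operator $R^2:L^2\to C^0$ is continuous with dense range. The sections of weight $i$ are therefore dense in $C^0(V)$, which gives the third property. ∎

By the Sard–Smale theorem, a generic $\varpi\in\mathcal P_k$ makes all irreducible solutions regular. This remains true if a fixed natural term is added to (3.1), and for one-parameter families of such terms. The constants $C_\alpha$ can also be chosen to allow the metric to vary along any one given smooth path.

## 6 Raising the rank

Call $\varpi\in\mathcal P_k$ *odd* if, for the metric $g_0$, two conditions hold:

- Equation (3.1) has no solutions on $V_k[\ell]$ for $\ell>0$.
- It has an odd number of solutions on $V_k$ up to gauge, all irreducible and regular.

By Proposition 3.3 and the implicit function theorem, the odd perturbations form an open set. For $k=0$, the only solution is the fixed connection on the line bundle $V_0$, and $0\in\mathcal P_0$ counts as odd.

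**Proposition 6.1** *For each $k\le M$, there are arbitrarily small odd perturbations in $\mathcal P_k$.*

**Proof of Proposition 6.1** Assume the assertion for $k-1$. Put $n=k+1$ and $\phi=\phi_k$. Make $P$, $\Phi$ and $\varrho$ from $\phi$, and write $\mu=\mu(\phi)$. The proof has six steps.

**Step 1** This step defines a family of equations with a parameter $t\ge0$. Choose these smooth functions:

- $\lambda(t)\in[0,1]$, with $\lambda(0)=0$ and $\lambda=1$ on $[1,\infty)$;
- $s(t)$, zero on $[0,1]$, with $s'>0$ on $(1,\infty)$ and $s\to\infty$;
- $\beta(\varrho)\in[0,1]$, zero for $\varrho\le\varepsilon$ and one for $\varrho\ge2\varepsilon$;
- a bump function $b:H^2(X;\mathbb R)\to[0,1]$, equal to one near $0$, whose lattice translates have disjoint supports.

The number $\varepsilon>0$ is fixed in Step 4.

Let $c\in H^2(X;\mathbb R)$ be the harmonic part of $\frac{i}{2\pi}\mathrm{tr}(PF_A)$, minus $x_k$. This is a smooth function of the configuration. It is continuous under weak convergence, since $F_A$ then converges weakly in $L^2$ and $P$ converges strongly. If $\phi$ takes values in a parallel line bundle $x_k+E$, then $c=E$.

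For each lattice class $E$, define $\eta_E$ by
$$(1-\tfrac1n)\,\eta_E+\tfrac1nF_{\det V_k}^+-F_{a_k}^+=\nu_E . \tag{6.1}$$
Then $\langle\!\langle\eta_E\rangle\!\rangle\notin\mathcal W^*$. For a finite set $\mathcal E$ of lattice classes, fixed in Step 2, put
$$\eta=\lambda(t)\sum_{E\in\mathcal E}b(c-E)\,\eta_E,\qquad
\mathfrak m=s\,(\mu-\beta\,\mathrm{tr}\mu\otimes\Phi)+\eta\otimes P .$$

For $\varpi\in\mathcal P_k$ with $\|\varpi\|\le1$, consider the equations
$$(F_A^+-\mathfrak m-\mathfrak p)_0=0,\qquad D_A\phi_i=\mathfrak q_i . \tag{6.2}$$
A *solution* below means a value of $t$ and a configuration on any $V_k[\ell]$ with $\ell\ge0$. At $t=0$, (6.2) is (3.1).

**Step 2** This step bounds the solutions in terms of $\sup|\eta|$, independently of $\varepsilon$ and $\varpi$.

Put $\Phi'=\beta\Phi+(1-\beta)/n$. The trace-free part of the first term of $\mathfrak m$ is $s(\mu-\mathrm{tr}\mu\otimes\Phi')$. Now
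$$\langle\mu\phi,\phi\rangle=|\phi|^4-\tfrac12|\sigma|^2\ge\tfrac12|\phi|^4,
\qquad
\langle(\mathrm{tr}\mu\otimes\Phi')\phi,\phi\rangle\le\tfrac12|\phi|^2\langle\Phi'\phi,\phi\rangle .$$
The second inequality holds because the trace-free part of a non-negative $2\times2$ matrix has norm at most $2^{-1/2}$ times its trace.

Lemma 4.1 gives $1-\Phi'\ge P/3n$. Hence a solution obeys
$$\langle F_A^+\phi,\phi\rangle\ge\frac{s}{6n}\langle P\phi,\phi\rangle^2-\zeta|\phi|^2 .$$
Integrate the Weitzenböck formula and use $\int\langle P\phi,\phi\rangle\ge1/n$. This bounds $s$, and so $t$. Lemma 3.1 then bounds $|\phi|$, and (6.2) bounds $|F_A^+|$. By Chern–Weil theory, $\ell$ and $\|F_A\|_{L^2}$ are bounded, and so is $|c|$.

In particular, all solutions with $\eta=0$ have $|c|\le C_0$, where $C_0$ does not depend on $\mathcal E$. Let $\mathcal E$ be the set of lattice classes with $|E|\le C_0$. With this choice made, Proposition 3.3 applies to every sequence of solutions.

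**Step 3** Take $\varpi=0$ in this step and the next. This step describes the solutions with $t\ge1$, $\varrho=0$ and $c\in\mathcal E$.

For such a solution, the bundle is a parallel sum $\Lambda\oplus U$, where $\Lambda=x_k+E$ is a line bundle that contains $\phi$. Also $\beta=0$ and $\eta=\eta_E$. Write the connection on $\Lambda$ as $a_k+B$, and put
$$\psi=\big(s(1-\tfrac1n)\big)^{1/2}\phi .$$
By (6.1), the $\Lambda$ block of (6.2) says that $(B,\psi)$ solves (2.2) with perturbation $\nu_E$. The $U$ block says that the connection on $U$ is an instanton.

Proposition 2.2 puts the lattice class of $E$ in $\mathcal B\cup\{0\}$. If it lay in $\mathcal B$, the fourth property in Proposition 2.3 would give $\Delta(U)<0$, since lowering $c_2$ only lowers the discriminant. This contradicts the Bogomolov inequality. Therefore
$$\Lambda\cong x_k,\qquad (B,\psi)\cong(B_0,\psi_0),\qquad t>1 .$$
By (2.3), the spinors $\phi_1,\dots,\phi_{k-1}$ have no component in $\Lambda$.

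Moreover, $U$ has no proper, non-zero parallel subbundle. To see this, let $m(W)=c_1(W)/\mathrm{rank}\,W$ denote the slope of a bundle $W$. A parallel $W\subset U$ has $m(W)^+=m(U)^+$, and so $m(W)=m(U)$. When $k\geq2$, the class $c_1(U)=c_1(V_{k-1})$ is primitive, which forces $W=U$. When $k=1$, $U$ is a line bundle.

**Step 4** This step proves the following for small $\varepsilon$:

> **(6.3)** Let $V'\oplus V''$ be a splitting of a solution, with $\phi$ in $V'$. Then $V'\cong x_k$, $t>1$, and $\phi_1,\dots,\phi_{k-1}$ take values in $V''$.

Take the trace of (6.2) over a parallel subbundle $W$ and project to harmonic forms. This shows that
$$m(W)^+-\frac{\langle\!\langle\mathrm{tr}_W\mathfrak m\rangle\!\rangle}{\mathrm{rank}\,W}\quad\text{does not depend on } W. \tag{6.4}$$
For the given splitting, $\mathfrak m$ vanishes on $V''$, and
$$\mathrm{tr}_{V'}\mathfrak m=s(1-\beta)\,\mathrm{tr}\mu+\eta .$$

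Suppose first that $s(1-\beta)=0$. Then $\langle\!\langle\eta\rangle\!\rangle\in\mathcal W$. But $\eta$ is a real multiple of a single $\eta_E$, so $\eta=0$. Now (6.4) gives $m(V')=m(V'')$, contrary to the primitivity of $c_1(V_k)$. Thus every solution with a splitting has $t>1$ and $\varrho<2\varepsilon$.

If $V'$ has rank one, then $\varrho=0$ and $c$ is a lattice class. Were $c$ outside $\mathcal E$, then $\eta$ would vanish and Step 2 would put $c$ in $\mathcal E$. So $c\in\mathcal E$, and Step 3 gives (6.3).

It remains to exclude a sequence of solutions with $\varepsilon\to0$ and $\mathrm{rank}\,V'\ge2$. Pass to a weak limit. It has $t\ge1$ and $\varrho=0$. Its bundle is a parallel sum
$$\Lambda\oplus U'\oplus V''$$
of three non-zero summands, where $\Lambda$ is a line that contains $\phi$ and $V'=\Lambda\oplus U'$. The limit of $c$ is a lattice class $E$. It lies in $\mathcal E$, for otherwise $\eta$ would vanish along the sequence from some point on, giving $|E|\le C_0$.

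Arrange that $\beta$ converges to a number $\beta_\infty$, and that $\beta\Phi$ converges weak-$*$ in $L^\infty$ to an endomorphism $\Psi$. Then $\Psi\ge0$, $\mathrm{tr}\,\Psi=\beta_\infty$, and $\Psi$ vanishes on $V''$. By the last assertion of Lemma 4.1, $\Psi$ also vanishes on $\Lambda$.

The limit solves (6.2) with $\Psi$ in place of $\beta\Phi$. The traces of $\mathfrak m$ on the three summands are
$$s\,\mathrm{tr}\mu+\eta_E,\qquad -\beta_\infty s\,\mathrm{tr}\mu,\qquad 0 .$$
By (6.4), the harmonic parts of the first two lie in $\mathcal W$. If $\beta_\infty>0$, this puts $\langle\!\langle\eta_E\rangle\!\rangle$ in $\mathcal W^*$, which is false. So $\beta_\infty=0$ and $\Psi=0$.

Step 3 now applies to the limit. It says that $U'\oplus V''$ has no proper, non-zero parallel subbundle. This is a contradiction.

Fix $\varepsilon$ so that (6.3) holds. Then (6.3) also holds for all sufficiently small $\varpi\in\mathcal P_k$. Indeed, a sequence of counterexamples with $\varpi\to0$ would have a weak limit that violates it for $\varpi=0$.

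**Step 5** Take $\varpi=\varpi'$, a small odd element of $\mathcal P_{k-1}$. This step describes the reducible solutions and their linearizations.

By (6.3), a reducible solution lives on $\Lambda\oplus U$, with $\phi$ in $\Lambda\cong x_k$ and the other spinors in $U$. The term $\varpi'$ is trace-free and vanishes on $\Lambda$. So the $\Lambda$ block is again (2.2), and its solution is $(B_0,\psi_0)$. This fixes $t$. It also gives $\det U$ the connection chosen on $\det V_{k-1}$.

The remaining equations are exactly (3.1) on $U\cong V_{k-1}[\ell]$, with perturbation $\varpi'$. Conversely, each solution of those equations gives a reducible solution of (6.2).

This correspondence is a bijection on gauge equivalence classes. The identification of $\Lambda$ with $x_k$ is unique up to a constant phase. The resulting phase on $\det U$ is absorbed by a scalar automorphism of $U$ and by the phases of the spinors. Thus the number of reducible solutions is odd, and all have $\ell=0$.

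The stabilizer of such a solution is a circle $\Gamma$, which rotates $\Lambda$ relative to $U$. The linearization of (6.2), with gauge fixing and with $t$ allowed to vary, splits into a $\Gamma$-invariant part and a normal part.

The invariant part is triangular. Its diagonal entries are the linearization of (2.2) at $(B_0,\psi_0)$ and that of (3.1) on $U$. Here $(t,\phi)$ serve as polar coordinates for $\psi$, since $s'>0$. Both entries are invertible.

On the normal part, $\Gamma$ acts with weights $\pm1$. Up to compact terms, this part is the sum of the following operators:

- $d^*+d^+$ with coefficients in $\Lambda\otimes U^*$, of complex index $-\chi(\Lambda\otimes U^*)-\chi(U\otimes\Lambda^{-1})$;
- the Dirac operator on the $U$ component of $\phi$, of index $\chi(U\otimes\Lambda^{-1})$;
- for each $i<k$, the Dirac operator on the $\Lambda$ component of $\phi_i$, of index $\chi(x_k-x_i)$.

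Since $U\cong\underline{\mathbb C}\oplus x_1\oplus\dots\oplus x_{k-1}$, these indices add up to
$$-\chi(x_k)=1 . \tag{6.5}$$

**Step 6** Choose a generic $\varpi\in\mathcal P_k$ very near $\varpi'$. All irreducible solutions of (6.2) are then regular, both in the family and at $t=0$.

By compactness and the invertibility of the invariant part, each reducible solution from Step 5 persists as exactly one reducible solution, and there are no others. By (3.2), irreducible solutions on $V_k[\ell]$ form a manifold of dimension $1-2(k+2)\ell$. Hence there are no solutions at all with $\ell>0$, and the space of solutions on $V_k$ is compact.

Near a reducible solution, this space has a Kuranishi model $f^{-1}(0)/\Gamma$. By (6.5), $f$ is an equivariant map from a ball in $\mathbb C^{j+1}$ to $\mathbb C^j$ for some $j\ge0$, with $\Gamma$ acting by scalars. Away from the origin, $f$ is transverse to zero.

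On a small sphere of generic radius, $f$ defines a transverse section of $\mathcal O(1)^{\oplus j}$ over $\mathbb{CP}^j$. Such a section has an odd number of zeros.

Remove these small neighborhoods of the reducible solutions. What remains is a compact 1-manifold. Its boundary consists of the solutions at $t=0$, together with an odd number of points for each reducible solution. The number of reducible solutions is odd, so the number of solutions at $t=0$ is odd. Thus $\varpi$ is odd. ∎

## 7 Instantons and flat connections

### 7.a Changing the metric

**Proposition 7.1** *Every metric on the blow-up $X$ admits an instanton on $V_M[\ell]$ for some $\ell\ge0$.*

**Proof of Proposition 7.1** Suppose that $g_1$ admits none. By Uhlenbeck compactness, neither do nearby metrics.

The metrics for which a given non-zero rational class is anti-self-dual have codimension $b^+>1$; see [DK, Section 4.3]. After a small change of $g_1$, there is therefore a path from $g_0$ to $g_1$ along which no such class is anti-self-dual. Since $c_1(V_M)$ is primitive, no instanton along this path has a proper, non-zero parallel subbundle.

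By compactness, two things then hold for small $\varpi\in\mathcal P_M$. All solutions of (3.1) along the path are irreducible, and there are none at $g_1$.

Choose $\varpi$ small, odd, and generic for the path. By (3.2), there are no solutions with $\ell>0$. The solutions on $V_M$ then form a compact 1-manifold with an odd number of boundary points. This is impossible. ∎

### 7.b The proof of Theorem 1.6

Let $X$ again denote the original manifold, and let $g$ be a metric on it. Choose metrics $g_m$ on the blow-up that agree with $g$ outside the balls of radius $1/m$ about the blown-up points. Proposition 7.1 gives instantons for the $g_m$ with discriminant at most $\Delta(V_M)$.

A subsequence of the associated $PU(N)$ connections converges on the complement of a finite subset of $X$. The limit extends to an anti-self-dual connection for $g$ on a $PU(N)$ bundle over $X$.

By the third property in Proposition 2.3, the characteristic class of this bundle in $H^2(X;\mathbb Z/N)$ is the reduction of $w$. So it is the projectivization of a bundle $V$ with $c_1(V)=w$. Energy does not increase in the limit, so $\Delta(V)\le\Delta(V_M)$. Take $\Delta_0=\Delta(V_M)$. ∎

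### 7.c The proof of Theorem 1.7

Only the existence of a flat connection needs proof. Since $\pi_2(G)=0$, a $G$-bundle over $Y$ is determined by its class in $H^2(Y;\pi_1G)$.

**Step 1** This step reduces to closed irreducible $Y$. If $Y$ has boundary, pull the bundle back to the double by the folding map. The result is spherically trivial, and a flat connection on it restricts to $Y$.

If $Y$ is closed, the characteristic class is a sum of classes on the prime summands. Representations of their fundamental groups combine to give one of the free product. On a summand $S^1\times S^2$, the class is zero by hypothesis. The other summands are irreducible.

It thus suffices to show that *every* $G$-bundle on a closed, orientable, irreducible $Y$ is flat.

**Step 2** This step reduces to $G=PU(N)$. A compact simple group not of type $A$ has a proper, connected, semisimple subgroup of maximal rank [BS]. By iteration, $G$ has a connected semisimple subgroup $G'$ of maximal rank whose simple factors all have type $A$.

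Since $G'$ contains a maximal torus, $\pi_1G'\to\pi_1G$ is onto. For any abelian group $\Gamma$, duality gives $H^2(Y;\Gamma)=H_1(Y)\otimes\Gamma$. Hence every $G$-bundle on $Y$ reduces to $G'$.

A $G'$-bundle is flat if and only if its quotient by the finite center is flat. That quotient has as structure group a product of groups $PU(N)$.

**Step 3** Let $G=PU(N)$. The characteristic class lifts to a class $w_Y\in H^2(Y;\mathbb Z)$. If $b_1(Y)=0$, then $w_Y$ is the class of a flat line bundle. Its sum with a trivial bundle of rank $N-1$ gives the required flat connection.

If $b_1(Y)>0$, use the following known theorem: *a closed, oriented, irreducible 3-manifold with $b_1>0$ embeds as a separating hypersurface in a closed symplectic 4-manifold $X$ with $b^+>1$, so that $H^2(X;\mathbb Z)\to H^2(Y;\mathbb Z)$ is onto.* This is [KM1, Proposition 15], applied to Gabai's taut foliations [Ga]. It rests on work of Eliashberg–Thurston, Eliashberg and Etnyre. Foliations of low regularity are covered by [Bo] and [KR].

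Extend $w_Y$ to a class $w$ on $X$. Give $X$ a metric that contains a product neck $[-T,T]\times Y$. Theorem 1.6 supplies an instanton with $c_1=w$ whose energy is bounded independently of $T$.

Some segment of the neck of length one therefore has energy at most $\zeta/T$. Let $T\to\infty$. By Uhlenbeck's theorem, a subsequence of the $PU(N)$ connections on these segments converges, without bubbling, to a flat connection on $(0,1)\times Y$. Its bundle has characteristic class $w_Y$ modulo $N$. ∎
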